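# An NC approximation scheme for Edmonds' problem, and linear matroid parity in quasi-NC

Claude

*Autonomous unpublished manuscript*

## Abstract

Koana and Kumabe use a Wronskian multiplicity bound to replace the variables of a symbolic matrix by explicit blocks that approximately preserve rank. We show that this idea also works with *scalars*, and for arbitrary symbolic matrices. For each fixed ε > 0 we construct a polynomial-size set of points on which every symbolic matrix attains a (1−ε) fraction of its rank, in characteristic zero or above a constant depending on ε. Hence Edmonds' problem has a deterministic NC approximation scheme. For linear matroid parity, a separate argument removes the error: the problem is in quasi-NC in every characteristic.

## 1. Introduction

Edmonds' problem asks for the rank of $A(x)=\sum_{e=1}^m x_eA_e$ over $F(x_1,\dots,x_m)$, where $A_e\in F^{n\times n}$. Computing it exactly amounts to identity testing for symbolic determinants.

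In *linear matroid parity* we are given $m$ pairs of vectors $\{a_e,b_e\}$, called lines. We seek as many lines as possible whose vectors are jointly independent. Lovász [Lov] showed that this is the case $A_e=a_eb_e^T-b_ea_e^T$ of Edmonds' problem. It generalizes both graph matching and linear matroid intersection.

### Best previous results

**Approximating the rank.**

- Bläser, Jindal and Pandey [BJP] gave a sequential deterministic PTAS. It was extended to entries of bounded degree in [BBJP].
- Chakraborty et al. [CDKMS] placed (1−ε)-approximation in catalytic logspace with polynomial time. They list it among the problems not known to be in NC.
- Chatterjee et al. [CGGRT] then put bipartite matching and noncommutative rank in NC. This estimates the rank within a factor of 2, but does not produce a scalar point of large rank.

To my knowledge, no explicit polynomial-size set of points was known to attain any constant fraction of the rank.

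**Linear matroid parity.** The problem is in RNC [Lov, NSV]. Quasi-NC algorithms are known for bipartite matching [FGT], linear matroid intersection [GT] and general matching [ST]. The first, and the decision version of the second, are now in NC [CGGRT]. Gurjar, Oki and Raj [GOR] put the *fractional* relaxation of linear matroid parity in quasi-NC and state the integral problem as open.

### New results

Let $K=n^2$, and let $\gamma\in F^*$ have multiplicative order greater than $mn^3$. Define a curve $g=(g_1,\dots,g_m)$ by
$$\beta_{e,i}=\gamma^{(e-1)K+i}\quad(0\le i<K),\qquad g_e(s)=\sum_{i=0}^{K-1}\frac1{s-\beta_{e,i}}.$$

**Theorem 1.** In every characteristic, every $A(x)=\sum_e x_eA_e$ with at most $n$ rows and columns satisfies
$$\operatorname{rank}_{F(s)}A(g(s))\ge\tfrac12\operatorname{rank}A(x).$$

**Theorem 2.** Fix $d\ge1$ and $0<\varepsilon<1$, and put $k=\lceil 2d/\varepsilon\rceil$. Suppose $F$ has characteristic $0$ or greater than $k$, and $\gamma$ has order greater than $(d+1)mn^3$. There is an explicit set $\mathcal H\subseteq F^m$ of size at most $(2dmn)^{2^{O(k)}}$ such that every $n\times n$ matrix $A(x)$ with entries of degree at most $d$ satisfies
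$$\max_{c\in\mathcal H}\operatorname{rank}A(c)\ge(1-\varepsilon)\operatorname{rank}A(x).$$
Such a point can therefore be found in NC over $\mathbb Q$. The same holds over a fixed finite field of characteristic greater than $k$, with the point in an extension field.

A *parity base* is a set of lines whose vectors form a basis of the ambient space. We identify it with its indicator vector in $\{0,1\}^m$. A *face* is the nonempty set of parity bases that minimize some real weight vector.

**Theorem 3.** There is an explicit set $\mathcal W\subseteq\mathbb Z_{\ge0}^m$, with size and entries bounded by $2^{O(\log^5m)}$, with the following property. For every instance with $m$ lines over any field and every face $\mathcal F$, some $w\in\mathcal W$ has a unique minimizer in $\mathcal F$.

Consequently, over $\mathbb Q$ or a finite field, linear matroid parity is in quasi-NC. This includes finding a maximum solution, and finding a minimum-weight parity base for polynomially bounded integer weights.

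### The idea

Koana and Kumabe [KK], building on [GK, CGGRT, KS], give each element its own high-order vanishing condition. A Wronskian limits how many such conditions a small space of polynomials can satisfy. This yields one explicit substitution that approximates many ranks at once, and the rest of their argument is designed to tolerate the error.

Their substitution uses blocks. For general symbolic matrices, blocks can overshoot the rank because they do not commute. We instead place the vanishing conditions at the *poles* of scalar functions and apply the Wronskian bound to the two *kernels* of the resulting matrix (Section 2). The curve works for all matrices simultaneously, so it can be applied repeatedly to reduce the error (Section 3).

Theorem 3 (Section 4) does not use Wronskians. It rests on a new sparsity lemma for faces of the matching polytope.

## 2. Proof of Theorem 1

Let $A_e\in F^{a\times b}$ with $a,b\le n$, and put $M(s)=A(g(s))$. Define
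$$\tau=\min\{\dim\Phi+\operatorname{codim}\Psi:\ \Phi\subseteq F^a,\ \Psi\subseteq F^b,\ A_e\Psi\subseteq\Phi\text{ for all }e\}.$$
Clearly $\operatorname{rank}A(x)\le\tau$, and $\tau$ is invariant under transposition. We prove the stronger statement $\operatorname{rank}M\ge\tau/2$.

### 2.1 Two standard tools

The first is the folded Wronskian bound of Guruswami and Kopparty [GK].

**Lemma 4.** Let $\mathcal P\subseteq F[s]$ be a space of dimension $k$, with $1\le k\le n$, of polynomials of degree at most $\delta\le mn^3$. For each $e$, let $\mathcal P_e\subseteq\mathcal P$ be a subspace whose members vanish at all the points $\beta_{e,i}$. Then
$$(K-n+1)\sum_e\dim\mathcal P_e\le k\delta.$$

*Proof.* For a basis $f_1,\dots,f_k$ of $\mathcal P$, let $W(s)=\det(f_j(\gamma^{i-1}s))_{i,j}$. It has degree at most $k\delta$, and a change of basis multiplies it by a nonzero constant.

Take a basis with distinct degrees. The top coefficient of $W$ is then a nonzero multiple of the Vandermonde determinant of the distinct elements $\gamma^{\deg f_j}$. So $W\ne0$.

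Now take a basis extending a basis of $\mathcal P_e$. At $s=\beta_{e,i}$ with $0\le i\le K-k$, all $\dim\mathcal P_e$ corresponding columns vanish. So $W$ has a zero of at least that order there. Counting zeros gives the bound. ∎

The second tool is the degree of a subspace $\mathcal N\subseteq F(s)^a$. Scale its Plücker coordinates to be coprime polynomials, and let $\deg\mathcal N$ be their largest degree. The annihilator $\mathcal N^\perp$ has the same Plücker coordinates up to order and sign, so $\deg\mathcal N^\perp=\deg\mathcal N$.

Moreover, $\mathcal N$ has a basis of polynomial vectors whose degrees sum to $\deg\mathcal N$, called a *minimal basis* [For]. To see this, take an $F[s]$-basis of $\mathcal N\cap F[s]^a$ of least total degree. Its leading coefficient vectors are independent, since otherwise one degree could be lowered. So some maximal minor attains the total degree. The maximal minors are coprime because the module is saturated.

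### 2.2 The degrees of the column and row spaces

Let $\mathcal C$ and $\mathcal R$ be the column and row spaces of $M$ over $F(s)$. Put $R=\sum_e\operatorname{rank}A_e$, and assume $R>0$. The next lemma is a case of the classical index-sum relation for rational matrices.

**Lemma 5.** $\deg\mathcal C+\deg\mathcal R\le KR$.

*Proof.* Split each $A_e$ into rank-one matrices. This gives $M=U\Delta^{-1}V$, where $U,V$ are constant and $\Delta$ is diagonal of order $KR$ with entries of the form $s-\beta_{e,i}$. By Cauchy–Binet, every minor of $M$, multiplied by $\det\Delta$, is a polynomial of degree at most $KR$.

Let $r=\operatorname{rank}M$, and let $(c_I)$ and $(\rho_J)$ be the coprime Plücker vectors of $\mathcal C$ and $\mathcal R$. The $r\times r$ minors of $M$ are $hc_I\rho_J$ for a single nonzero $h\in F(s)$. The products $c_I\rho_J$ are coprime, so $h\det\Delta$ is a polynomial. Hence $\deg(c_I\rho_J)\le KR$ for all $I,J$. ∎

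For $\Phi\subseteq F^a$, write $\Phi(s)$ for its span over $F(s)$.

**Lemma 6.** Suppose that $\dim(\mathcal C\cap\Phi(s))<\frac12\dim\Phi$ for every nonzero subspace $\Phi\subseteq F^a$. Then $\deg\mathcal C>KR/2$.

*Proof.* Let $w_1,w_2,\dots$ be a minimal basis of $\mathcal C^\perp$, with degrees $\delta_j$. By Lemma 5, $\delta_j\le KR\le mn^3$. Taking residues in $w_j^TM=0$ gives
$$w_j(\beta_{e,i})^TA_e=0\quad\text{for all }e,i.\tag{1}$$

Let $U_e$ be the column space of $A_e$. For $\lambda\ge0$, let $\Phi_\lambda$ be a subspace attaining
$$\varphi(\lambda)=\max_{\Phi\subseteq F^a}\Big(\sum_e\dim(\Phi\cap U_e)-\lambda\dim\Phi\Big).$$
The function $\varphi$ is continuous and piecewise linear, with slope $-\dim\Phi_\lambda$ away from its breakpoints. Also $\varphi(0)=R$, and $\varphi(\lambda)=0$ for $\lambda\ge m$. Hence
$$\int_0^\infty\dim\Phi_\lambda\,d\lambda=R.\tag{2}$$

Put $K'=K-n+1$. We claim that if $w_j$ does not annihilate $\Phi_\lambda$, then $\delta_j\ge K'\lambda$.

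Consider the $F$-linear map $u\mapsto w_j^Tu$ on $\Phi_\lambda$. Let $\Phi'$ be its kernel, and let $\mathcal P$ be its image, of dimension $k\ge1$. Let $\mathcal P_e$ be the image of $\Phi_\lambda\cap U_e$. Comparing $\Phi_\lambda$ with $\Phi'$ in the definition of $\varphi$ gives
$$\sum_e\dim\mathcal P_e=\sum_e\big(\dim(\Phi_\lambda\cap U_e)-\dim(\Phi'\cap U_e)\big)\ge\lambda k.$$
By (1), Lemma 4 applies and gives $K'\lambda k\le k\delta_j$. This proves the claim.

The common kernel of the $w_j$ on $\Phi_\lambda(s)$ is $\mathcal C\cap\Phi_\lambda(s)$. If $\Phi_\lambda\neq0$, the hypothesis shows that at least $(\dim\Phi_\lambda+1)/2$ of the $w_j$ do not annihilate $\Phi_\lambda$. So for every $\lambda>0$,
$$\#\{j:\delta_j\ge K'\lambda\}\ge\frac{n+1}{2n}\dim\Phi_\lambda.$$
Integrating over $\lambda$ and using (2),
$$\deg\mathcal C=\sum_j\delta_j\ge\frac{(n+1)(n^2-n+1)}{2n}R=\frac{n^3+1}{2n}R>\frac{KR}2.\qquad∎$$

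### 2.3 Induction

Keep $n$ and $g$ fixed, and induct on $a+b$. If all $A_e$ are zero, then $\tau=0$.

Otherwise, by Lemma 5, the hypothesis of Lemma 6 cannot hold for both $M$ and $M^T$. After transposing if necessary, there is a nonzero $\Phi\subseteq F^a$ with $\dim(\mathcal C\cap\Phi(s))\ge\frac12\dim\Phi$.

Compose every $A_e$ with the quotient map $F^a\to F^a/\Phi$. The new matrix $M'$ and its parameter $\tau'$ satisfy
$$\operatorname{rank}M'\le\operatorname{rank}M-\tfrac12\dim\Phi,\qquad\tau\le\tau'+\dim\Phi.$$
By induction $\tau'\le2\operatorname{rank}M'$. Hence $\tau\le2\operatorname{rank}M$. ∎

## 3. Proof of Theorem 2

Let $L$ be any extension field of $F$, and let $t,s_1,s_2,\dots$ be new indeterminates. Write $g_J=\sum_{i\in J}g(s_i)$. All matrices in this section have at most $n$ rows and columns.

**Lemma 7.** Let $T(x)$ be a matrix of homogeneous forms of degree $j$ over $L$, where $1\le j\le k$. Then $\operatorname{rank}T(g_J)\ge4^{-j}\operatorname{rank}T(x)$ for some $J\subseteq[j]$.

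*Proof.* The polarization
$$\widetilde T(x^1,\dots,x^j)=\sum_{J\subseteq[j]}(-1)^{j-|J|}\,T\Big(\sum_{i\in J}x^i\Big)$$
is linear in each $x^i$, and $\widetilde T(x,\dots,x)=j!\,T(x)$. Since $j!\ne0$ in $F$, we have $\operatorname{rank}\widetilde T\ge\operatorname{rank}T$.

Substitute $g(s_i)$ for $x^i$, one index at a time. At each step apply Theorem 1 over the field generated by $L$ and the other variables. In total the rank drops by a factor of at most $2^j$. One of the $2^j$ summands has at least a $2^{-j}$ fraction of the remaining rank. ∎

The next lemma uses the observation of [BJP, BBJP] that a point far from maximum rank admits low-order improvements. Lemma 7 lets us make linearly many of these improvements at once.

Let $\rho=\operatorname{rank}A(x)$ and
$$\eta=\frac{\varepsilon}{2k(k+1)4^k}.$$

**Lemma 8.** If $c\in L^m$ and $r=\operatorname{rank}A(c)<(1-\varepsilon)\rho$, then $\operatorname{rank}A(c+tg_J)\ge r+\eta\rho$ for some $J\subseteq[k]$.

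*Proof.* Fix a nonsingular $r\times r$ submatrix of $A(c)$. Let $S(t,x)$ be the Schur complement of the corresponding submatrix of $A(c+tx)$. It is a power series in $tx$ with zero constant term:
$$S(t,x)=\sum_{j\ge1}t^jT_j(x),$$
where $T_j$ is homogeneous of degree $j$. Its rank is $\rho-r>\varepsilon\rho$.

Up to a unit of $L(x)[[t]]$, a nonzero minor of $S$ of order $\rho-r$ is a minor of $A(c+tx)$ of order $\rho$. Its $t$-adic valuation is therefore at most $d\rho$. So the $\rho-r$ exponents in the Smith form of $S$ sum to at most $d\rho$. At most $d\rho/k\le\varepsilon\rho/2$ of them exceed $k$, and hence at least $\varepsilon\rho/2$ of them are at most $k$.

The exponents that are at most $k$ are determined by $S$ modulo $t^{k+1}$. So $\sum_{j\le k}t^jT_j$ has rank at least $\varepsilon\rho/2$, and some $T_j$ with $j\le k$ has rank at least $\varepsilon\rho/(2k)$. Lemma 7 gives a set $J$ with
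$$\operatorname{rank}T_j(g_J)\ge\frac{\varepsilon\rho}{2k4^k}.$$

Let $r'=\operatorname{rank}S(t,g_J)$, so that $\operatorname{rank}A(c+tg_J)=r+r'$. By the Smith form, $S(t,g_J)=P(t)Q(t)$ for power series matrices with inner dimension $r'$. Comparing coefficients of $t^j$ gives $T_j(g_J)=\sum_{i=0}^jP_iQ_{j-i}$, which has rank at most $(k+1)r'$. Thus $r'\ge\eta\rho$. ∎

**The set $\mathcal H$.** Put $q=k\lceil1/\eta\rceil=2^{O(k)}$ and
$$\mathcal G=\sum_{i=1}^qt_i\,g(s_i),$$
where all $t_i$ and $s_i$ are independent indeterminates.

Add the summands $k$ at a time. Specializing the new $t_i$ to $0$ shows that the rank never decreases. Specializing each of them to $t$ or $0$, Lemma 8 shows that the rank rises by at least $\eta\rho$ as long as it is below $(1-\varepsilon)\rho$. Hence
$$\operatorname{rank}A(\mathcal G)\ge(1-\varepsilon)\rho.$$

Let $D(s)=\prod_{e,i}(s-\beta_{e,i})$. Any minor of $A(\mathcal G)$, multiplied by $\prod_iD(s_i)^{dn}$, is a polynomial of degree at most $dmn^3$ in each variable. The set
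$$\Omega=\{\gamma^i:\ mK\le i\le mK+dmn^3\}$$
has $dmn^3+1$ elements and contains no pole of $g$. So a nonzero minor is nonzero at some point of $\Omega^{2q}$. We take $\mathcal H=\mathcal G(\Omega^{2q})$.

**The algorithm.** Over $\mathbb Q$, take $\gamma=2$. All points then have polynomial bit length and can be computed in NC. Over a fixed finite field, pass to an extension of polynomial size and find $\gamma$ by exhaustive search. Compute the ranks at all points of $\mathcal H$ in parallel [Mul], and return the best point. ∎

By the Jacobian criterion, Theorem 2 also gives an NC approximation scheme for the transcendence degree of bounded-degree polynomials over $\mathbb Q$.

## 4. Proof of Theorem 3

The notation of this section is independent of the previous ones. As in [FGT, GT, ST], we choose weights in rounds and pass to smaller and smaller faces. We measure progress by dimension alone. The main step shows that a face whose projection has large dimension contains a very sparse direction.

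We identify edge sets with their indicator vectors, and write $\|x\|_I=\sum_{e\in I}|x_e|$.

### 4.1 A sparsity lemma for graphs

**Lemma 9.** Let $G=(V,E)$ be a graph with real edge costs $c$, and let $I\subseteq E$ with $|I|=d\ge1$. Suppose the differences of minimum-cost perfect matchings, projected to $I$, span a space of dimension $D>d/2$. Then some $x\in\mathbb Z^E$ satisfies
$$c\cdot x=0\qquad\text{and}\qquad0<\|x\|_I=O(\log^3(2d)).$$

*Proof.* Edmonds' weighted matching algorithm ([Edm]; see [Sch, §26.2]) provides a laminar family $\mathcal L$ of odd vertex sets containing all singletons, real numbers $y_v$, and numbers $z_B\ge0$ for the non-singletons $B\in\mathcal L$. Call an edge $uv$ *tight* if
$$c(uv)=y_u+y_v-\sum_{B\ni u,v}z_B.$$
These data have two properties.

- Every minimum-cost perfect matching consists of tight edges, and has $(|B|-1)/2$ edges inside each $B$ with $z_B>0$.
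- For each non-singleton $B\in\mathcal L$, the maximal members of $\mathcal L$ properly inside $B$ are joined in an odd cycle by tight edges.

Let $d(B)$ be the number of edges of $I$ inside $B$, and put $h=2+\log_2d$.

**Step 1: canonical matchings and a short tree connecting them.**

For $B\in\mathcal L$ and $v\in B$ we define a perfect matching $N_B(v)$ of $B-v$. For a singleton it is empty. Otherwise let $C_0,\dots,C_{2k}$ be the odd cycle of $B$, with indices modulo $2k+1$. Write its edges as $e_i=p_iq_{i+1}$, where $p_i,q_i\in C_i$. For $v\in C_i$ put
$$N_B(v)=N_{C_i}(v)+\sum_{j=i+1,\,i+3,\dots,\,i+2k-1}\big(e_j+N_{C_j}(p_j)+N_{C_{j+1}}(q_{j+1})\big).$$
This matching consists of tight edges and has $(|B'|-1)/2$ edges inside every $B'\in\mathcal L$ with $B'\subseteq B$.

We claim that there is a tree $T_B$ on the set $B$, not necessarily a subgraph of $G$, with
$$\sum_{vv'\in T_B}\|N_B(v)-N_B(v')\|_I\le h\,d(B).\tag{3}$$

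If $v,v'\in C_i$, then $N_B(v)-N_B(v')=N_{C_i}(v)-N_{C_i}(v')$. Direct subtraction also gives
$$N_B(p_i)-N_B(q_{i+2})=e_{i+1}-e_i+N_{C_{i+1}}(p_{i+1})-N_{C_{i+1}}(q_{i+1}).$$
Since $2k+1$ is odd, the links $p_iq_{i+2}$ join the sets $C_i$ in a single cycle. Omit one link for which $d(C_{i+1})$ is largest. Let $T_B$ consist of the remaining links and the trees $T_{C_i}$.

In (3), the new links contribute at most 2 for each cycle edge in $I$, plus $d(C)$ for each set $C$ on the cycle other than the chosen largest one. Every such $C$ has $d(C)\le d(B)/2$. Over the whole recursion, each edge of $I$ is therefore charged at most $2+\log_2d$. This proves (3).

**Step 2: an auxiliary graph.**

Let $\mathcal L^+$ consist of the singletons and the sets with $z_B>0$. From now on, "child" and "parent" refer to the inclusion tree of $\mathcal L^+\cup\{V\}$.

In each non-singleton $B\in\mathcal L^+$, call one child with largest $d(\cdot)$ *heavy*. All other members of $\mathcal L^+$, including all children of $V$, are *light*. Each edge of $I$ lies inside at most $h$ light sets.

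For $B\in\mathcal L^+$, a *$B$-matching at $v$* is a perfect matching of $B-v$ by tight edges that has $(|B'|-1)/2$ edges inside every $B'\in\mathcal L^+$ with $B'\subseteq B$. The matching $N_B(v)$ is one. Summing the tightness equations shows that every $B$-matching at $v$ has cost $\kappa_B-y_v$, where $\kappa_B$ depends only on $B$.

Define a directed multigraph $\Gamma$ with arc labels in $\mathbb Z^E$. It has a node $v^+$ for each $v\in V$, and a node $(C,v)$ for each light $C$ and each $v\in C$. For each light $C$ with parent $B$, it has the following arcs:

- an arc $u^+\to(C,v)$ labelled $e$, for each tight edge $e=uv$ with $v\in C$ and $u\in B\setminus C$;
- an arc $(C,v)\to(C,v')$ labelled $N_C(v)-N_C(v')$, for each edge $vv'$ of $T_C$, oriented arbitrarily.

Each edge of $G$ gives at most two arcs of the first kind. By (3),
$$\sum_{\text{arcs}}\|\text{label}\|_I\le2d+h^2d.\tag{4}$$

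A walk may traverse an arc backwards, which negates its label. The label of a walk is the sum of its signed arc labels.

Give $v^+$ the potential $-y_v$. Give $(C,v)$ the potential $y_v-\sum_{B'\supseteq B}z_{B'}$, where $B$ is the parent of $C$. The cost of each arc label equals the potential of the head minus the potential of the tail. Hence **the label of every closed walk has cost zero.**

Let $Z$ be the rational span of the labels of closed walks, and write $\equiv$ for congruence modulo $Z$.

**Step 3: $Z$ contains all differences of minimum-cost perfect matchings.**

We prove the following by induction on $B\in\mathcal L^+$. Let $N$ and $N'$ be $B$-matchings at $v$ and $v'$. Then:

- (i) some walk from $v^+$ to $v'^+$ has label $\equiv N'-N$;
- (ii) if $B$ is light, some walk from $(B,v')$ to $(B,v)$ has label $\equiv N'-N$.

Statement (i) for $B$ implies (ii) for $B$. Indeed, (i) with equal endpoints gives $N\equiv N_B(v)$ and $N'\equiv N_B(v')$. The path in $T_B$ from $v'$ to $v$ has label $N_B(v')-N_B(v)$.

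Statement (i) is trivial for singletons. For other $B$ we may assume that $v$ lies in the heavy child. The general case follows by comparing both matchings with $N_B(v_0)$, for some $v_0$ in that child.

Inside each child $C$, the matchings $N$ and $N'$ restrict to $C$-matchings at some vertices $a_C$ and $a'_C$. Let $\Delta_C$ be the restriction of $N'-N$ to the edges inside $C$.

Contract the children, and keep two copies of any edge that lies in both matchings. The edges between children form disjoint alternating cycles and one alternating path of even length, possibly zero. The path runs from the heavy child to the child containing $v'$, and its first edge, if any, is in $N'$.

Traverse the path from the heavy child, and traverse each cycle in either direction. Call a child *negative* if it is entered by an edge of $N'$, and *positive* otherwise. Signs alternate along each component. The heavy child is positive, so **every negative child is light**. We can therefore follow each component in $\Gamma$:

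1. In a positive child $C$, go from $a_C^+$ to $(a'_C)^+$ using (i). The label is $\equiv\Delta_C$.
2. Follow the next edge $e\in N'$ along the arc $(a'_C)^+\to(C',a'_{C'})$. The label is $e$.
3. In the negative child $C'$, go from $(C',a'_{C'})$ to $(C',a_{C'})$ using (ii). The label is $\equiv\Delta_{C'}$.
4. Follow the next edge $e\in N$ backwards along the arc $a_{C''}^+\to(C',a_{C'})$. The label is $-e$.

The cycles give closed walks, and the path gives a walk from $v^+$ to $v'^+$. The sum of all their labels is $\equiv N'-N$. This proves (i).

Finally, apply the same traversal to the children of $V$ and two minimum-cost perfect matchings $M,M'$. Only cycles occur, and all children are light. Hence $M'-M\in Z$.

**Step 4: a short cycle.**

Fix a spanning forest of $\Gamma$. The labels of its fundamental cycles span $Z$. By Step 3, we can choose $D$ non-forest arcs whose fundamental cycles have linearly independent labels after projection to $I$.

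Let $\Gamma'$ consist of the forest and these arcs. Its cycle space has dimension $D$, and every cycle of $\Gamma'$ has a label with nonzero projection to $I$.

A multigraph whose cycle space has dimension $D$ contains $\Omega(D/\log(2D))$ edge-disjoint cycles [EP]. To recall the argument, delete vertices of degree at most one and suppress vertices of degree two. What remains has a loop, or has minimum degree at least three and at most $2D$ vertices. In either case it has a cycle with $O(\log(2D))$ edges. Removing this cycle lowers the dimension by $O(\log(2D))$, and we repeat.

By (4), one of these edge-disjoint cycles of $\Gamma'$ has a label $x$ with
$$0<\|x\|_I=O\big(h^2d\log(2D)/D\big)=O(\log^3(2d)).$$
By Step 2, $c\cdot x=0$. ∎

### 4.2 Transfer to linear matroid parity

The obstacle noted in [GOR] is that no linear description of the matroid parity polytope is known. We need only an optimality certificate for one sufficiently irrational weight vector.

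Let $V$ be the indexed set of the $2m$ given vectors, and view a parity base also as a subset of $V$. The algorithm of Iwata and Kobayashi works over any field and with real weights. It terminates with the following certificate. (See [IK, §§4–5], conditions (BT1), (BT2) and (DF1)–(DF3). Property (b) is (BT1) combined with their pivoting lemma.)

**Theorem (Iwata–Kobayashi).** Let $w\in\mathbb R^m$, and suppose a parity base exists. Then there exist

- a parity base $B$ and a set $T$ of new elements, partitioned into pairs $\{b_i,t_i\}$;
- a set $B^*\subseteq V^*:=V\cup T$ with $B^*\cap V=B$;
- a matrix $C^*$ with rows $B^*$ and columns $V^*\setminus B^*$;
- sets $H_i\subseteq V^*$, numbers $q_i\ge0$ and a function $p:V^*\to\mathbb R$,

with the following properties.

- (a) $H_i$ is the union of $\{t_i\}$, some lines, and some pairs $\{b_j,t_j\}$ with $j\ne i$.
- (b) For $X\subseteq V$, the set $B\triangle X$ is a basis if and only if the submatrix of $C^*$ on the rows and columns in $X\cup T$ is nonsingular.
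- (c) $p(v)+p(v')=w_e$ for each line $e=\{v,v'\}$.
- (d) If $C^*_{uv}\ne0$, then $p(v)-p(u)\ge\sum\{q_i:\ |H_i\cap\{u,v\}|=1\}$.
- (e) Each pair $\{b_i,t_i\}$ consists of some $u\in B^*$ and $v\notin B^*$ with $p(v)-p(u)=q_i$.

For a face $\mathcal F$, let $W(\mathcal F)\subseteq\mathbb Q^m$ be the span of the differences of its members.

**Lemma 10.** There is an integer $\ell=O(\log^3(2m))$, depending only on $m$, with the following property. Let $\mathcal F$ be a face and let $I\subseteq[m]$. If the projection of $W(\mathcal F)$ to $I$ has dimension greater than $|I|/2$, then $W(\mathcal F)$ contains an integer vector $x$ with $0<\|x\|_I\le\ell$.

*Proof.* Write $W=W(\mathcal F)$, and let $u_1,\dots,u_r$ be a rational basis of $W^\perp$. A weight vector defining $\mathcal F$ is a real combination of the $u_i$. Perturb its coefficients slightly so that they become linearly independent over $\mathbb Q$. The resulting vector $w$ is constant on $\mathcal F$ and still defines $\mathcal F$. Moreover,
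$$x\in\mathbb Q^m\text{ and }w\cdot x=0\quad\Longrightarrow\quad x\in W.\tag{5}$$

Take the Iwata–Kobayashi certificate for $w$. Let $G$ be the graph on $V^*$ whose edges are the $m$ lines and the pairs $uv$ with $C^*_{uv}\ne0$. Put $\sigma_e=1$ for lines in $B$ and $\sigma_e=-1$ for the other lines. Give line $e$ the cost $c(e)=\sigma_ew_e$, and give all other edges cost zero.

For a perfect matching $M$ of $G$, let $X$ be the union of the lines not in $M$, and put $B_M=B\triangle X$. Viewing $B_M$ as a set of lines, we have
$$(B_M-B_{M'})_e=\sigma_e(M-M')_e\quad\text{for every line }e.\tag{6}$$
In particular, $w(B_M)-c(M)$ does not depend on $M$.

The non-line edges of $M$ perfectly match $X\cup T$. By (a), $|(X\cup T)\cap H_i|$ is odd, so at least one of these edges crosses $H_i$. Summing (d) over them gives
$$p\big((X\cup T)\setminus B^*\big)-p\big((X\cup T)\cap B^*\big)\ge\sum_iq_i.$$
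By (c) and (e), the left side equals $w(B_M)-w(B)+\sum_iq_i$. So $w(B_M)\ge w(B)$ for every perfect matching $M$.

By (b), every parity base equals $B_M$ for some $M$, since a nonsingular matrix has a nonzero term in its determinant. Every member of $\mathcal F$ has weight at most $w(B)$. Hence every member of $\mathcal F$ equals $B_M$ for a *minimum-cost* perfect matching $M$.

By (6), Lemma 9 applies to $G$ and $I$. Let $x'$ be the vector it provides, and put $x_e=\sigma_ex'_e$ for each line $e$. Then $\|x\|_I=\|x'\|_I$ and $w\cdot x=c\cdot x'=0$. By (5), $x\in W$. ∎

The graph $G$ and the irrational weights appear only in the analysis. They may change from one face to the next.

### 4.3 Halving the dimension

Fix a prime $P$ with $m(2m+1)^\ell<P\le2m(2m+1)^\ell$. For $0\le t<P$, define the weight vector $w_t(e)=t^e\bmod P$ for $e\in[m]$.

**Lemma 11.** For every face $\mathcal F$ there is a $t$ such that the face $\mathcal F'$ of minimizers of $w_t$ in $\mathcal F$ satisfies $\dim W(\mathcal F')\le\frac12\dim W(\mathcal F)$.

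*Proof.* Let $W=W(\mathcal F)$ have dimension $d$. We may assume $d\ge1$. Choose $I\subseteq[m]$ with $|I|=d$ such that the projection $W\to\mathbb Q^I$ is bijective.

At most $(2m+1)^\ell$ nonzero vectors of $W$ project to an integer vector of $\ell_1$-norm at most $\ell$. Scale each of them to a primitive integer vector $x$. The polynomial $\sum_ex_et^e$ is nonzero modulo $P$, so it has at most $m$ roots. By the choice of $P$, some $w_t$ is orthogonal to none of these vectors.

Now $W(\mathcal F')\subseteq W$ is orthogonal to $w_t$, and it projects injectively to $I$. If its dimension exceeded $d/2$, then by Lemma 10 it would contain one of the listed vectors. This is a contradiction. ∎

After $k=\lfloor\log_2m\rfloor+1$ rounds the dimension is zero, so one parity base remains. Every set of lines has $w_t$-weight less than $mP$. Minimizing $w_{t_1},\dots,w_{t_k}$ in turn is therefore the same as minimizing a single member of
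$$\mathcal W=\Big\{\sum_{i=1}^k(mP)^{k-i}w_{t_i}:\ 0\le t_1,\dots,t_k<P\Big\}.$$
Since $P=2^{O(\log^4m)}$, the size and entries of $\mathcal W$ are $2^{O(\log^5m)}$. This proves the first assertion of Theorem 3.

### 4.4 The algorithm

We follow [MVV, NSV]. If the ambient dimension is odd, there is no parity base. Otherwise, the standard Pfaffian expansion gives
$$\det\Big(\sum_e\theta^{w_e}(a_eb_e^T-b_ea_e^T)\Big)=\Big(\sum_{\text{parity bases }B}\pm\det(B)\,\theta^{w(B)}\Big)^2.$$
If $w$ has a unique minimizer $B$, the lowest term has degree $2w(B)$. A line belongs to $B$ exactly when deleting it removes this term.

Run this test in parallel for all lines and all $w\in\mathcal W$, and check each candidate for being a parity base. Berkowitz's algorithm [Ber] computes these determinants in polylogarithmic depth and quasipolynomial size.

For polynomially bounded integer input weights $w_0$, first shift them to be nonnegative. This is harmless because all parity bases have the same size. Use the weights $Nw_0+w$ for $w\in\mathcal W$, where $N$ exceeds the entry sum of every member of $\mathcal W$. One of them isolates a member of the face defined by $w_0$. Return the verified candidate of least $w_0$-weight.

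For maximum cardinality, pad the ambient dimension to be even. Add every pair of standard basis vectors as a new line of weight 1, and give the original lines weight 0. Every independent set of original lines extends to a parity base using new lines. So a minimum-weight parity base contains a maximum solution of the original instance. ∎

## 5. Limitations

Theorem 2 needs its assumption on the characteristic only for polarization in Lemma 7. In smaller characteristic, the arguments here give only the factor 1/2 of Theorem 1.

Theorem 3 gives quasi-NC, not NC. For the special case of graph matching, the bound $n^{O(\log^2n)}$ of [ST] remains better than the one obtained here.
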